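\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\conv}{\mathop{\rm conv}}

\title{Concavity of the expected number of vertices\\ of random polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The expected number of vertices of the convex hull of $N$ uniform points in a convex body is one of the basic quantities of stochastic geometry. We prove that it is a strictly concave function of $N$, for every convex body and in every dimension $n\geq 2$. This is new already in the plane, and it strengthens the monotonicity asked for by Vu. The result comes from a convexity property of the Ulam floating bodies of log-concave measures, which we obtain from shadow systems and an inequality of Pr\'ekopa--Leindler type. We also treat intrinsic volumes, and we determine the limiting behavior of the increments of the vertex number.
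\end{abstract}

\section{Introduction}

\subsection{Random polytopes and the monotonicity problem}

Random polytopes connect convex geometry with probability and with the analysis of algorithms. Let $K$ be a convex body in $\R^n$, $n\geq2$, and let $X_1,X_2,\ldots$ be independent and uniformly distributed in $K$. We write
\[
[K]_N=\conv\{X_1,\ldots,X_N\},\qquad u_N=\E f_0([K]_N),
\]
where $f_0$ counts vertices. Efron's identity \cite{Efron} relates $u_N$ to volume:
\begin{equation}\label{eq:Efron}
u_N=N\left(1-\frac{\E|[K]_{N-1}|}{|K|}\right),\qquad N\geq1.
\end{equation}

Most of what is known about $u_N$ is asymptotic. B\'ar\'any and Larman \cite{BL} showed that it lies between constant multiples of $\log^{n-1}N$ and $N^{(n-1)/(n+1)}$. They also showed that for a typical body, in the sense of Baire category, it comes close to each of these rates along a subsequence. Such results say little about consecutive terms, since a new point creates at most one vertex but may remove many. Vu \cite[\S 8]{Vu} asked whether $u_N$ is at least increasing in $N$.

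Devillers, Glisse, Goaoc, Moroz and Reitzner \cite{DGGMR} proved this for $n=2$. Monotonicity of face numbers is also known for the ball and for related rotationally invariant distributions \cite{BR,Bonnet,KTZ}. Recently Aiger \cite{Aiger} settled the case $n=3$. He expressed $\E|[K]_N|$ through the volumes of Dupin's bodies of buoyancy centers, also called Ulam floating bodies, and proved a first-order differential inequality for their radial functions.

In this paper we determine the sign of the \emph{second} difference of $u_N$. As far as we know, it was not known for general convex bodies in any dimension $n\geq2$. A positive concave sequence is nondecreasing, so this question contains Vu's.

Our approach has points in common with work on the empirical Petty projection inequalities of Paouris, Pivovarov and Tatarko \cite{PPT}. They use a quantity that is jointly convex in the parameter of a shadow system and in an auxiliary variable, and they integrate out the latter with the Pr\'ekopa--Leindler inequality. They also pass between random and deterministic bodies by means of random zonotopes. We use a similar joint convexity argument in Lemma \ref{lem:shadow}, for a hyperplane that turns about an axis, which gives a curvature bound for the lift zonoid. We also use random zonotopes, to transfer this bound to random polytopes. The reduction to Ulam floating bodies, and their study along rays from the centroid, are due to Aiger in dimension three. The second-order estimate is the new ingredient.

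\subsection{Concavity of the vertex number}

Let $B_{N,t}$ denote a binomial random variable with $N$ trials and success probability $t$. Our main result represents $u_N$ as a positive mixture of elementary concave sequences.

\begin{theorem}\label{thm:main}
Let $K$ be a convex body in $\R^n$, $n\geq2$. There is a positive Borel measure $\lambda$ on $(0,1]$, with $\int t\,d\lambda(t)=1$ and $\lambda((0,1))>0$, such that
\begin{equation}\label{eq:mixture}
u_N=\int_{(0,1]}\E\min\{B_{N,t},\,n+1\}\,d\lambda(t),\qquad N\geq1.
\end{equation}
Consequently, for every $N\geq n$,
\begin{equation}\label{eq:second}
u_{N+2}-2u_{N+1}+u_N=-\binom Nn\int_{(0,1]}t^{n+2}(1-t)^{N-n}\,d\lambda(t)<0,
\end{equation}
and the increments $u_{N+1}-u_N$ are positive and strictly decreasing for $N\geq n$.
\end{theorem}

The content of the theorem is that $\lambda$ is positive. Besides concavity, this gives an infinite family of inequalities: by \eqref{eq:second}, the sequence $\binom Nn^{-1}(2u_{N+1}-u_N-u_{N+2})$, $N\geq n$, is completely monotone.

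For $n\leq3$ and $N\geq n+1$, each face number of $[K]_N$ is almost surely an increasing affine function of $f_0$. Thus the whole expected $f$-vector is strictly concave in these dimensions. For $n\geq4$ we make no claim about faces of positive dimension, whose monotonicity remains open.

Theorem \ref{thm:main} allows us to differentiate asymptotic formulas. Let
\[
\pi_N=\frac{\E|K\setminus[K]_N|}{|K|}=\frac{u_{N+1}}{N+1}
\]
be the probability that $X_{N+1}\notin[K]_N$, and let $\Omega(K)$ be the affine surface area of $K$. A theorem of Sch\"utt \cite{Schutt} (see also \cite{BFH}) states that, for a constant $c_n>0$ and every convex body $K$,
\begin{equation}\label{eq:Schutt}
\lim_{N\to\infty}N^{\frac2{n+1}}\,\pi_N=c_n\,\Omega(K)\,|K|^{-\frac{n-1}{n+1}}.
\end{equation}

\begin{cor}\label{cor:increments}
Let $K$ be a convex body in $\R^n$, $n\geq2$. For $N\geq n+1$,
\begin{equation}\label{eq:lower}
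u_{N+1}-u_N\geq\frac{(n-1)^2}{2n(n+1)}\,\pi_N^2\geq\frac{(n-1)^2(n+1)}{2n(N+1)^2}.
\end{equation}
Moreover,
\begin{equation}\label{eq:limit}
\lim_{N\to\infty}N^{\frac2{n+1}}\,(u_{N+1}-u_N)=\frac{n-1}{n+1}\,c_n\,\Omega(K)\,|K|^{-\frac{n-1}{n+1}}.
\end{equation}
\end{cor}

For comparison, the lower bound in \cite{Aiger} for $n=3$ is $(N-1)2^{2-N}$. Given that $X_{N+1}\notin[K]_N$, the expected number of vertices that $X_{N+1}$ removes is $1-(u_{N+1}-u_N)/\pi_N$. By \eqref{eq:Schutt} and \eqref{eq:limit}, this tends to $2/(n+1)$ whenever $\Omega(K)>0$, with no smoothness assumption on $K$.

\subsection{Ulam floating bodies of log-concave measures}

The geometric statement behind Theorem \ref{thm:main} holds for more general distributions. For a probability measure $\mu$ on $\R^n$ with finite first moment and $0<v\leq1$, set
\[
M_v(\mu)=\left\{\frac1v\int x\,\varphi(x)\,d\mu(x):\ 0\leq\varphi\leq1,\ \int\varphi\,d\mu=v\right\}.
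\]
These are the zonoid trimmed regions of Koshevoy and Mosler \cite{KM97}. When $\mu$ is uniform on $K$, they are the Ulam floating bodies of Huang, Slomka and Werner \cite{HSW}.

We work with $s$-concave measures (see \S\ref{sec:measures}). The case $s=0$ is that of log-concave measures, and the uniform measure on a convex body in $\R^n$ has $s=1/n$. Put
\[
p(s)=\frac{3-s}{1+s},\qquad\text{so that}\qquad p(0)=3,\quad p(1/n)=\frac{3n-1}{n+1}.
\]
Note that $p(1/n)<n$ for $n\geq2$.

\begin{theorem}\label{thm:radial}
Let $n\geq2$ and $0\leq s\leq1/n$. Let $\mu$ be an $s$-concave probability measure on $\R^n$ with a density and with barycenter at the origin, and let $p=p(s)$. Then for every $\theta\in S^{n-1}$, the radial function satisfies that
\[
(0,1)\ni v\mapsto\rho_{M_v(\mu)}(\theta)^p
\]
is convex. Consequently, if $n\geq p$, then $v\mapsto|M_v(\mu)|^{p/n}$ is convex.
\end{theorem}

The exponent is at most $3$ in every dimension, so the theorem also applies to marginals. Write $[\mu]_N$ for the convex hull of $N$ independent samples from $\mu$, and $V_j$ for the $j$th intrinsic volume.

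\begin{theorem}\label{thm:intrinsic}
Let $n\geq2$ and $0\leq s\leq1/n$. Let $\mu$ be an $s$-concave probability measure on $\R^n$ with a density, and let $p(s)\leq j\leq n$. Then for every $j$-dimensional subspace $E$, the sequences
\[
N\,\E|P_E[\mu]_{N-1}|\qquad\text{and}\qquad N\,\E V_j([\mu]_{N-1}),\qquad N\geq1,
\]
are convex.
\end{theorem}

This covers every log-concave measure when $j\geq3$. For a convex body $K$ it shows that
\[
N\,\E\bigl(V_j(K)-V_j([K]_{N-1})\bigr)
\]
is concave and nondecreasing in $N$ for $j\geq3$, and also for $j=2$ if $n\leq3$. In particular, this holds for the surface area in all dimensions $n\geq3$.

\section{Preliminaries}

\subsection{Convex bodies}

We write $\|\cdot\|$ for the Euclidean norm, $|\cdot|$ for Lebesgue measure in the appropriate dimension, and $P_E$ for the orthogonal projection onto $E$. For a real number $a$, we put $a_+=\max\{a,0\}$. If $L$ is a convex body with the origin in its interior, its radial function is $\rho_L(\theta)=\max\{r:r\theta\in L\}$, and
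\begin{equation}\label{eq:polar}
|L|=\frac1n\int_{S^{n-1}}\rho_L(\theta)^n\,d\theta.
\end{equation}
By Kubota's formula, $V_j(L)$ is a fixed positive multiple of the average of $|P_EL|$ over all $j$-dimensional subspaces $E$. We refer to \cite{Schneider} for these facts.

\subsection{Concave measures}\label{sec:measures}

For $s>0$, a probability measure $\mu$ is $s$-concave if
\[
\mu((1-t)A+tB)^s\geq(1-t)\mu(A)^s+t\mu(B)^s
\]
for all Borel sets $A,B$ of positive measure and all $t\in[0,1]$. For $s=0$ we require $\mu((1-t)A+tB)\geq\mu(A)^{1-t}\mu(B)^t$. The property passes to affine images. By the Brunn--Minkowski inequality, the uniform measure on a convex body in $\R^n$ is $1/n$-concave.

If an $s$-concave measure with $s\geq0$ has a density, then it has a log-concave density $f$ \cite{Borell}. Let $S$ be the support. Then $f$ is positive and continuous on the interior of $S$, and $f(x)\leq Ce^{-c\|x\|}$ for some $C,c>0$. From now on, $\mu$ denotes a probability measure with a log-concave density $f$.

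\subsection{The lift zonoid}

The lift zonoid of $\mu$ is the convex body
\[
Z=\left\{\int(1,x)\,\varphi(x)\,d\mu(x):\ 0\leq\varphi\leq1\right\}\subset\R\times\R^n;
\]
see \cite{KM98}. Its section at height $v\in(0,1]$ is $\{v\}\times vM_v(\mu)$. We identify an affine function $\ell$ on $\R^n$ with the vector $(\ell(0),\nabla\ell)\in\R^{n+1}$. The support function of $Z$ is then
\[
h(\ell)=\int\ell_+\,d\mu.
\]
Let $\mathcal U$ be the open set of affine functions that take both signs on the interior of $S$. Equivalently, $\ell\in\mathcal U$ if $0<\mu(\ell>0)<1$.

\begin{lemma}\label{lem:smooth}
The function $h$ is differentiable at every nonconstant $\ell$, and it is of class $C^2$ on $\mathcal U$. For affine functions $Y$ and $W$,
\[
Dh(\ell)Y=\int_{\{\ell>0\}}Y\,d\mu,\qquad
D^2h(\ell)[Y,W]=\frac1{\|\nabla\ell\|}\int_{\{\ell=0\}}YWf\,d\mathcal H^{n-1}.
\]
For $\ell\in\mathcal U$, we have $D^2h(\ell)[Y,Y]>0$ unless $Y$ is a multiple of $\ell$.
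\end{lemma}

\begin{proof}
The first formula follows from dominated convergence, since $\mu(\ell=0)=0$. Near a given element of $\mathcal U$, choose coordinates $x=(x',x_n)$ with $\partial_n\ell>0$, and write $\{\ell=0\}$ as a graph $x_n=k_\ell(x')$. Then
\[
Dh(\ell)Y=\int_{\R^{n-1}}\int_{k_\ell(x')}^\infty(Yf)(x',x_n)\,dx_n\,dx'.
\]
The derivative of $\ell\mapsto k_\ell(x')$ in the direction $W$ is $-W(x',k_\ell(x'))/\partial_n\ell$. A hyperplane that meets the interior of $S$ intersects $\partial S$ in an $\mathcal H^{n-1}$-null set. Hence $f$ is continuous at $(x',k_\ell(x'))$ for almost every $x'$. Dominated convergence, with the exponential bound on $f$, now gives the second formula and its continuity in $\ell$.

If $D^2h(\ell)[Y,Y]=0$, then $Y$ vanishes on a nonempty relatively open subset of $\{\ell=0\}$, so it is a multiple of $\ell$.
\end{proof}

\section{Convexity along shadow systems}

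\subsection{Analytic tools}

We use two consequences of inequalities of Pr\'ekopa--Leindler type \cite{Borell,BrLi}. The first is Pr\'ekopa's theorem that marginals of log-concave functions are log-concave. The second is a case of the Borell--Brascamp--Lieb inequality.

\begin{theorem}\label{thm:BBL}
If $\Phi:\R^2\to(0,\infty]$ is convex, then $t\mapsto\left(\int_\R\Phi(r,t)^{-4}\,dr\right)^{-1/3}$ is convex.
\end{theorem}

\subsection{Shadow systems}

A shadow system is a family of sets obtained by moving the points of a given set in a common direction, each with its own constant speed \cite{RS}. We only need the shears $(y,z)\mapsto(y,z-ty)$ of the plane. They carry each superlevel set of a log-concave density $F$ through a shadow system in the vertical direction. We record a weighted measure of the trace of these sets on the positive horizontal axis:
\[
J_F(t)=\int_0^\infty y^2F(y,ty)\,dy,\qquad t\in\R.
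\]
The next lemma is a case of Ball's extension \cite{Ball} of a theorem of Busemann \cite{Busemann}. We include a short proof by joint convexity, in the manner of \cite{CFPP,PPT}.

\begin{lemma}\label{lem:shadow}
Let $F$ be a log-concave probability density on $\R^2$ that is positive near the origin. Then $J_F^{-1/3}$ is a finite, positive, convex function on $\R$.
\end{lemma}

\begin{proof}
We have $0<J_F<\infty$, because $F$ is positive near the origin and decays exponentially. The function $F^{-1/4}$ is convex, with values in $(0,\infty]$. Hence its perspective
\[
\Phi(r,t)=r\,F(1/r,t/r)^{-1/4},\qquad r>0,
\]
extended by $\infty$ for $r\leq0$, is jointly convex in $(r,t)$. The substitution $y=1/r$ gives $J_F(t)=\int\Phi(r,t)^{-4}\,dr$, and Theorem \ref{thm:BBL} applies.
\end{proof}

\subsection{A curvature bound for the lift zonoid}

For $\ell\in\mathcal U$, define the positive numbers
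\begin{equation}\label{eq:apm}
a_+=\int_{\{\ell>0\}}\ell\,d\mu,\qquad a_-=\int_{\{\ell<0\}}(-\ell)\,d\mu.
\end{equation}
The following estimate bounds the second derivative of $h$ from below by first-order quantities.

\begin{prop}\label{prop:key}
Let $\ell\in\mathcal U$ and let $Y$ be an affine function. Put
\[
b_+=\int_{\{\ell>0\}}Y\,d\mu,\qquad b_-=\int_{\{\ell<0\}}Y\,d\mu,\qquad Q=D^2h(\ell)[Y,Y].
\]
Then
\begin{equation}\label{eq:key}
\frac{b_+}{a_+}+\frac{b_-}{a_-}\leq\sqrt{2Q}\left(\frac1{\sqrt{a_+}}+\frac1{\sqrt{a_-}}\right).
\end{equation}
\end{prop}

\begin{proof}
Let $X$ have law $\mu$, let $\xi$ be an independent centered Gaussian variable with variance $\varepsilon>0$, and let $\phi$ be the density of $\xi$. The pair $(Y(X)+\xi,\ell(X))$ has density
\[
F(y,z)=\frac1{\|\nabla\ell\|}\int_{\{\ell=z\}}f(x)\,\phi(y-Y(x))\,d\mathcal H^{n-1}(x).
\]
It is log-concave by Pr\'ekopa's theorem, and it is positive near the origin because $\ell\in\mathcal U$. By Lemma \ref{lem:smooth},
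\[
J_F(0)\leq\int_\R y^2F(y,0)\,dy=Q+\varepsilon D^2h(\ell)[1,1]=:Q_\varepsilon.
\]

We first shear $F$ so that $J_F$ becomes maximal at $t=0$. By Lemma \ref{lem:shadow}, there is $\beta\in\R$ with
\[
J_F(t)^{-1/3}\geq J_F(0)^{-1/3}(1+\beta t),\qquad t\in\R.
\]
Let $\widetilde F(y,z)=F(y-\beta z,z)$, which is the density of $(Y(X)+\xi+\beta\ell(X),\ell(X))$, and let $J=J_{\widetilde F}$. If $\beta t<1$, a change of variable gives
\[
J(t)^{-1/3}=(1-\beta t)\,J_F\Bigl(\frac t{1-\beta t}\Bigr)^{-1/3}\geq J_F(0)^{-1/3}=J(0)^{-1/3}.
\]
Thus $J^{-1/3}$ has a local minimum at $0$. It is convex by Lemma \ref{lem:shadow} applied to $\widetilde F$, so the minimum is global. Hence $J\leq Q_\varepsilon$ on $\R$.

Next, the substitution $z=ty$ yields
\begin{align*}
\int_0^\infty J(t)\,dt&=\iint_{y>0,\,z>0}y\,\widetilde F\,dy\,dz\geq\iint_{z>0}y\,\widetilde F\,dy\,dz=b_++\beta a_+,\\
\int_0^\infty tJ(t)\,dt&=\iint_{y>0,\,z>0}z\,\widetilde F\,dy\,dz\leq a_+.
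\end{align*}
Among functions on $(0,\infty)$ with values in $[0,Q_\varepsilon]$ and a given integral, the first moment is smallest for $Q_\varepsilon$ times the indicator of an initial interval. Therefore $(\int_0^\infty J)^2\leq2Q_\varepsilon\int_0^\infty tJ$, and so
\[
b_++\beta a_+\leq\sqrt{2Q_\varepsilon a_+}.
\]
The same argument on the half-line $t<0$ gives
\[
b_--\beta a_-\leq\sqrt{2Q_\varepsilon a_-}.
\]
Divide these inequalities by $a_+$ and $a_-$, respectively, and add them. The parameter $\beta$ cancels, and letting $\varepsilon\to0$ proves \eqref{eq:key}.
\end{proof}

\section{Convexity of Ulam floating bodies}

The parameter $s$ enters only through the following comparison of $a_+$ with $a_-$. Put
\[
\gamma=\frac{1-s}{1+s},\qquad\text{so that}\qquad p(s)=1+2\gamma.
\]

\begin{lemma}\label{lem:oneD}
Suppose that $\mu$ is $s$-concave, $0\leq s\leq1$. Let $\ell\in\mathcal U$ and $v=\mu(\ell>0)$. Then
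\[
\frac{v^2}{1-v}\,a_-\leq(1-v+\gamma)\,a_+.
\]
\end{lemma}

\begin{proof}
When $s=0$, the formulas below are to be read as their limits as $s\to0$. Let $P(z)=\mu(\ell\leq z)$. The function $P^s$ (or $\log P$, if $s=0$) is concave on $\{P>0\}$. Taking a supporting line at $z=0$, we get
\[
P(z)\leq(1-v)(1+s\sigma z)_+^{1/s},\qquad z\in\R,
\]
for some $\sigma$. Here $\sigma>0$, since $P(z)\to1$ as $z\to\infty$. It follows that
\[
a_-=\int_{-\infty}^0P(z)\,dz\leq\frac{1-v}{(1+s)\sigma}.
\]
Put $w=v/(1-v)$. Then
\[
a_+=\int_0^\infty(1-P(z))\,dz\geq\int_0^\infty\bigl(1-(1-v)(1+s\sigma z)^{1/s}\bigr)_+dz
=\frac{1-v}\sigma\int_0^w\frac{(1+r)^s-1}s\,dr.
\]
The last equality computes the same area by horizontal slices, at the heights $(1-v)(1+r)$. For $0\leq r\leq w$, the inequalities of Jensen and Bernoulli give
\[
\frac{(1+r)^s-1}s=\int_0^r(1+t)^{s-1}dt\geq r\Bigl(1+\frac r2\Bigr)^{s-1}\geq\frac{2r}{2+(1-s)w}.
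\]
Hence $a_+\geq\frac{1-v}{\sigma}\cdot\frac{w^2}{2+(1-s)w}$, and therefore
\[
w^2a_-\leq\frac{2+(1-s)w}{1+s}\,a_+=\bigl(1+\gamma(1+w)\bigr)a_+.
\]
Multiplying by $1-v=1/(1+w)$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radial}]
Fix $\theta\in S^{n-1}$. If $0<v<1$ and $\ell\neq0$, then $\ell_+>v\ell$ almost everywhere. Since $\mu$ has barycenter $0$, this gives
\begin{equation}\label{eq:interior}
h(\ell)>v\,\ell(0).
\end{equation}
Thus $(v,0)$ is an interior point of $Z$, and we may define
\[
\psi(v)=\max\{r:(v,r\theta)\in Z\}>0,\qquad\rho(v)=\rho_{M_v(\mu)}(\theta)=\frac{\psi(v)}v.
\]

We begin by computing the first two derivatives of $\psi$. Let
\[
\mathcal A_i=\{\ell\text{ affine}:\langle\nabla\ell,\theta\rangle=i\},\qquad i=0,1.
\]
Fix $v_0\in(0,1)$, and let $\ell$ be an outer normal of $Z$ at $(v_0,\psi(v_0)\theta)$. By \eqref{eq:interior} we have $\langle\nabla\ell,\theta\rangle>0$, so we may assume that $\ell\in\mathcal A_1$. As $h$ is differentiable at $\ell$,
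\[
(v_0,\psi(v_0)\theta)=\int_{\{\ell>0\}}(1,x)\,d\mu.
\]
In particular, $\ell\in\mathcal U$, and $Dh(\ell)Y=v_0Y(0)$ for all $Y\in\mathcal A_0$.

The form $D^2h(\ell)$ is positive definite on $\mathcal A_0$, by Lemma \ref{lem:smooth}. The implicit function theorem therefore gives a $C^1$ curve $v\mapsto\ell_v\in\mathcal A_1\cap\mathcal U$, defined near $v_0$, such that
\begin{equation}\label{eq:critical}
\int_{\{\ell_v>0\}}Y\,d\mu=Dh(\ell_v)Y=v\,Y(0)\qquad\text{for all }Y\in\mathcal A_0.
\end{equation}
This says that $\int_{\{\ell_v>0\}}(1,x)\,d\mu=(v,r\theta)$ for some $r$. That point of $Z$ has outer normal $\ell_v\in\mathcal A_1$, so $r=\psi(v)$. Consequently,
\begin{equation}\label{eq:psi}
\mu(\ell_v>0)=v,\qquad\psi(v)=h(\ell_v)-v\,\ell_v(0).
\end{equation}

Let $\dot\ell=\frac d{dv}\ell_v$, which belongs to $\mathcal A_0$. Differentiating \eqref{eq:psi} and using \eqref{eq:critical}, we find $\psi'(v)=-\ell_v(0)$. So $\psi$ is of class $C^2$. Differentiating \eqref{eq:critical} and then taking $Y=\dot\ell$, we obtain
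\[
\omega:=-\psi''(v)=\dot\ell(0)=D^2h(\ell_v)[\dot\ell,\dot\ell]\geq0.
\]
Let $a_\pm$ be the quantities \eqref{eq:apm} for $\ell_v$. Since $a_+=h(\ell_v)$ and $a_+-a_-=\ell_v(0)$,
\begin{equation}\label{eq:apsi}
a_+=\psi-v\psi',\qquad\psi=(1-v)a_++va_-.
\end{equation}

Now apply Proposition \ref{prop:key} with $Y=\dot\ell$. Here $Q=\omega$. By \eqref{eq:critical} we have $b_+=v\omega$, and since $\int\dot\ell\,d\mu=\dot\ell(0)$, we have $b_-=(1-v)\omega$. In view of \eqref{eq:apsi}, inequality \eqref{eq:key} reads
\[
\frac{\omega\psi}{a_+a_-}\leq\sqrt{2\omega}\;\frac{\sqrt{a_+}+\sqrt{a_-}}{\sqrt{a_+a_-}}.
\]
By the Cauchy--Schwarz inequality,
\[
(\sqrt{a_+}+\sqrt{a_-})^2\leq\bigl((1-v)a_++va_-\bigr)\Bigl(\frac1{1-v}+\frac1v\Bigr)=\frac\psi{v(1-v)}.
\]
Combining the last two displays gives
\[
\omega\psi\leq\frac{2a_+a_-}{v(1-v)}.
\]
Lemma \ref{lem:oneD} and \eqref{eq:apsi} then yield
\begin{equation}\label{eq:omega}
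v^2\omega\psi\leq2a_+\Bigl(va_-+\frac{v^2}{1-v}a_-\Bigr)\leq2a_+\psi+2\gamma a_+^2.
\end{equation}

Finally, $\rho=\psi/v$ satisfies $\rho'=-a_+/v^2$ and $\rho''=-\omega/v+2a_+/v^3$. Since $p-1=2\gamma$, we conclude from \eqref{eq:omega} that
\[
v^4\bigl(\rho\rho''+(p-1)(\rho')^2\bigr)=-v^2\omega\psi+2a_+\psi+2\gamma a_+^2\geq0.
\]
This means that $(\rho^p)''\geq0$, which is the first assertion.

By \eqref{eq:polar}, $|M_v(\mu)|^{p/n}$ is a constant multiple of the $L^{n/p}(S^{n-1})$ norm of the nonnegative function $\rho_{M_v(\mu)}^p$. If $n\geq p$, the second assertion follows from the triangle inequality.
\end{proof}

\begin{Remark}
For log-concave measures, the exponent $3$ cannot be replaced by $2$. Let $\mu$ be the law of $(1-\eta,G)$, where $\eta$ is standard exponential and $G$ is an independent standard Gaussian vector. Then
\[
\rho_{M_v(\mu)}(e_1)=\frac{1-v}v\log\frac1{1-v}=1-\frac v2-\frac{v^2}6-\cdots,
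\]
and the $q$th power of this function is not convex near $0$ if $0<q<7/3$.
\end{Remark}

\section{Expected volumes from random zonotopes}

For $N\geq n+1$, let $U_N$ be the $(n+1)$st smallest of $N$ independent uniform variables on $[0,1]$. Its density is $(n+1)\binom N{n+1}v^n(1-v)^{N-n-1}$.

The case $N=n+1$ of the next identity is the volume formula for the lift zonoid \cite{KM98}. For uniform measures in $\R^3$ it is \cite[Proposition 4.2]{Aiger}, which is also proved with random zonotopes. We give an argument for all dimensions. The tiling that it uses is the rhomboid tiling of Edelsbrunner and Osang \cite{EO}.

\begin{prop}\label{prop:identity}
For $N\geq n+1$, we have $\E|[\mu]_N|=\E|M_{U_N}(\mu)|$.
\end{prop}

\begin{proof}
Let $X_1,X_2,\ldots$ be independent with law $\mu$. Almost surely, no $n+1$ of them lie on a hyperplane and no $n+2$ lie on a sphere. For a set $I$ of $n+1$ indices, let $\Delta_I$ be the volume of $\conv\{X_i:i\in I\}$, and let $D_I$ be the open circumscribed ball of this simplex. We omit the subscript when $I=\{1,\ldots,n+1\}$.

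The Delaunay triangulation of $[\mu]_N$ consists of the simplices with $I\subseteq\{1,\ldots,N\}$ for which $D_I$ contains none of $X_1,\ldots,X_N$. Hence
\begin{equation}\label{eq:Delaunay}
\E|[\mu]_N|=\binom N{n+1}\,\E\bigl[\Delta\,\chi(\mu(D))\bigr],\qquad\chi(v)=(1-v)^{N-n-1}.
\end{equation}

For $m\geq n+2$, put $\widetilde X_i=(1,X_i,\|X_i\|^2)$ and consider the zonotopes
\[
Z_m=\frac1m\sum_{i=1}^m[0,(1,X_i)]\subset\R^{n+1},\qquad
\widetilde Z_m=\frac1m\sum_{i=1}^m[0,\widetilde X_i]\subset\R^{n+2}.
\]
The projections of the lower facets of $\widetilde Z_m$ tile $Z_m$. The face of $\widetilde Z_m$ with outer normal $(\ell,-1)$ is
\[
\frac1m\sum_{i:\,q(X_i)>0}\widetilde X_i+\frac1m\sum_{i:\,q(X_i)=0}[0,\widetilde X_i],\qquad\text{where }q(x)=\ell(x)-\|x\|^2.
\]
It is a facet exactly when $I=\{i:q(X_i)=0\}$ has $n+1$ elements, and in that case $\{q>0\}=D_I$. Each such subset $I$ of $\{1,\ldots,m\}$ arises from a unique $\ell$.

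Thus $Z_m$ is tiled by parallelepipeds indexed by these sets $I$. The tile indexed by $I$ has volume $n!\,\Delta_I/m^{n+1}$. On it, the first coordinate $z_0$ lies in $[k_I/m,(k_I+n+1)/m]$, where $k_I$ is the number of points among $X_1,\ldots,X_m$ that lie in $D_I$. Since $\chi$ is Lipschitz on $[0,1]$,
\[
\E\int_{Z_m}\chi(z_0)\,dz=\binom m{n+1}\frac{n!}{m^{n+1}}\,\E\Bigl[\Delta\bigl(\chi(k/m)+O(1/m)\bigr)\Bigr].
\]

Let $m\to\infty$. Almost surely $k/m\to\mu(D)$, so the right-hand side tends to $\frac1{n+1}\E[\Delta\,\chi(\mu(D))]$. By the strong law of large numbers applied to support functions, $Z_m\to Z$ almost surely in the Hausdorff metric. Moreover, $|Z_m|\leq|B_2^n|\bigl(\frac1m\sum_{i\leq m}\|X_i\|\bigr)^n$, which is bounded in $L^2$. Hence the left-hand side tends to
\[
\int_Z\chi(z_0)\,dz=\int_0^1\chi(v)\,v^n\,|M_v(\mu)|\,dv.
\]
Inserting the resulting equality into \eqref{eq:Delaunay} proves the proposition.
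\end{proof}

\section{Concavity of the vertex number}

We first prove Theorem \ref{thm:intrinsic}. Its proof contains the representation needed for Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:intrinsic}]
The polytope $P_E[\mu]_N$ is the convex hull of $N$ samples from the marginal of $\mu$ on $E$, which is again $s$-concave. By Kubota's formula, it is therefore enough to treat the volume in the case $j=n\geq p(s)$. We may assume that $\mu$ has barycenter $0$.

Let $m(v)=|M_v(\mu)|$. By Theorem \ref{thm:radial}, $m$ is convex on $(0,1)$. Also $m(v)\to0$ as $v\to1$, because $Z$ is compact and its section at height $1$ is a single point. A nonnegative convex function with this limit can be written as
\begin{equation}\label{eq:repr}
m(v)=\int_{(0,1]}(t-v)_+\,d\lambda(t).
\end{equation}
Here $\lambda$ is the positive measure $m''$ on $(0,1)$, together with an atom of mass $-m'(1^-)$ at $1$.

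For $N\geq n+1$, we have
\begin{equation}\label{eq:beta}
\E(t-U_N)_+=\frac1{N+1}\,\E(B_{N+1,t}-n-1)_+.
\end{equation}
Indeed, both sides vanish at $t=0$, and both have derivative $\Prob(B_{N,t}\geq n+1)$. Combining \eqref{eq:repr} and \eqref{eq:beta} with Proposition \ref{prop:identity}, we get
\begin{equation}\label{eq:SN}
S_N:=N\,\E|[\mu]_{N-1}|=\int_{(0,1]}\E(B_{N,t}-n-1)_+\,d\lambda(t)
\end{equation}
for $N\geq n+2$. For $N\leq n+1$, both sides are zero.

The second difference of $k\mapsto(k-n-1)_+$, taken over $k,k+1,k+2$, equals $1$ if $k=n$ and $0$ otherwise. Conditioning on the first $N$ trials, we obtain
\begin{equation}\label{eq:Ssecond}
S_{N+2}-2S_{N+1}+S_N=\int_{(0,1]}t^2\,\Prob(B_{N,t}=n)\,d\lambda(t)\geq0.
\end{equation}
This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By affine invariance, we may assume that $|K|=1$ and that $K$ has centroid $0$. Let $\mu$ be uniform on $K$, and let $m$, $\lambda$ and $S_N$ be as above, with $s=1/n$.

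We have $M_v(\mu)\subseteq K$. Each interior point of $K$ is the centroid of arbitrarily small balls in $K$, so it belongs to $M_v(\mu)$ for all small $v$. Hence $m(v)\to1$ as $v\to0$, and \eqref{eq:repr} gives $\int t\,d\lambda=1$. It follows that $N=\int\E B_{N,t}\,d\lambda(t)$.

Efron's identity \eqref{eq:Efron} says that $u_N=N-S_N$. Since $k-(k-n-1)_+=\min\{k,n+1\}$, formula \eqref{eq:mixture} follows from \eqref{eq:SN}. The identity in \eqref{eq:second} follows from \eqref{eq:Ssecond}.

It remains to prove strictness. By Theorem \ref{thm:radial},
\begin{equation}\label{eq:kappa}
m^\kappa\text{ is convex on }[0,1],\qquad\text{where }\kappa=\frac{3n-1}{n(n+1)}=1-\frac{(n-1)^2}{n(n+1)}<1,
\end{equation}
and $m(0)=1$, $m(1)=0$. Therefore $m(v)\leq(1-v)^{1/\kappa}<1-v$ on $(0,1)$. So $m$ is not affine, which means that $\lambda((0,1))>0$. This gives the strict inequality in \eqref{eq:second}.

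The increments of $u_N$ are thus strictly decreasing for $N\geq n$. If one of them were nonpositive, then $u_N$ would tend to $-\infty$. Hence they are all positive.
\end{proof}

\section{The increments and their limit}

In this last section we derive the quantitative statements about $u_{N+1}-u_N$.

\begin{proof}[Proof of Corollary \ref{cor:increments}]
Both statements are affinely invariant, so we keep the normalization and notation of the preceding proof. Put
\[
g(v)=\int_{(0,v]}t\,d\lambda(t).
\]
An additional trial increases $\min\{B_{N,t},n+1\}$ exactly when it is a success and $B_{N,t}\leq n$. For $N\geq n+1$ we have $\Prob(B_{N,t}\leq n)=\Prob(U_N\geq t)$. So \eqref{eq:mixture} gives
\[
u_{N+1}-u_N=\int_{(0,1]}t\,\Prob(U_N\geq t)\,d\lambda(t)=\E\,g(U_N).
\]

By \eqref{eq:repr}, $g(v)=1-m(v)+vm'(v)$ for almost every $v\in(0,1)$. By \eqref{eq:kappa}, the tangent line of $m^\kappa$ at $v$ takes a value at most $1$ at the origin. In other words, $m^\kappa-\kappa vm^{\kappa-1}m'\leq1$. Hence $g(v)\geq\Theta(m(v))$ almost everywhere, where
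\[
\Theta(x)=1-x-\frac{x^{1-\kappa}-x}\kappa.
\]
We have $\Theta(1)=\Theta'(1)=0$, and $\Theta''(x)=(1-\kappa)x^{-\kappa-1}\geq1-\kappa$ on $(0,1]$. Thus $\Theta(x)\geq\frac{1-\kappa}2(1-x)^2$. Jensen's inequality and Proposition \ref{prop:identity} now yield
\[
u_{N+1}-u_N\geq\frac{1-\kappa}2\bigl(1-\E\,m(U_N)\bigr)^2=\frac{(n-1)^2}{2n(n+1)}\,\pi_N^2.
\]
Since $\pi_N=u_{N+1}/(N+1)\geq(n+1)/(N+1)$, this proves \eqref{eq:lower}.

For the limit, put $\alpha=\frac{n-1}{n+1}$, and let $L$ be the right-hand side of \eqref{eq:Schutt}. Then $u_N/N^\alpha\to L$. Fix $\delta\in(0,1)$ and let $k=\lfloor\delta N\rfloor$. For large $N$, concavity gives
\[
\frac{u_{N+k}-u_N}k\leq u_{N+1}-u_N\leq\frac{u_N-u_{N-k}}k.
\]
Multiply by $N^{1-\alpha}$ and let $N\to\infty$. The outer terms tend to
\[
L\,\frac{(1+\delta)^\alpha-1}\delta\qquad\text{and}\qquad L\,\frac{1-(1-\delta)^\alpha}\delta.
\]
Both of these tend to $\alpha L$ as $\delta\to0$, which proves \eqref{eq:limit}.
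\end{proof}

\end{document}
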